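\documentclass[11pt,a4paper,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,lmodern}
\usepackage[top=2cm, bottom=2cm, left=2cm, right=2cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Blow-up at the maximal rate for the intercritical inhomogeneous NLS equation: classification and existence without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study finite time blow-up for the inhomogeneous nonlinear Schr\"odinger (INLS) equation
$$i\partial_t u+\Delta u+|x|^{-b}|u|^{2\sigma}u=0,\qquad x\in\R^N,$$
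in the intercritical range with $\sigma<2/N$. Cardoso and Farah proved that $\|\nabla u(t)\|_{L^2}\lesssim (T^*-t)^{a-1}$ on time average, where $a=\frac{2-N\sigma}{2-N\sigma+b}$. We describe what happens at this rate, for $H^1$ data of any size and with no symmetry. The normalized averaged rate always has a limit. At the scale $(T^*-t)^a$, the collapsing mass splits into point masses that fall self-similarly into the origin. We find the optimal constant in the upper bound, and we show that it is reached exactly when the solution behaves as a single ground state of the homogeneous NLS equation in free fall. We then construct solutions made of any finite number of falling ground states, which shows that these bounds are sharp. The classification also applies to radial solutions of the classical 3D cubic NLS equation, with spheres in place of points.
\end{abstract}

\section{Introduction}

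This paper is about the blow-up dynamics of the inhomogeneous nonlinear Schr\"odinger (INLS) equation
\begin{equation}\label{PVI}
\begin{cases}
i\partial_t u+\Delta u+|x|^{-b}|u|^{2\sigma}u=0,\quad x\in\R^N,\ t>0,\\
u(0)=u_0\in H^1 .
\end{cases}
\end{equation}
The scaling of the equation preserves the $\dot H^{s_c}$ norm for $s_c=\frac N2-\frac{2-b}{2\sigma}$, and the problem is intercritical when $0<s_c<1$. We work in the range
\begin{equation}\label{range}
N\ge3,\qquad 0<b<\min\Big\{\frac N2,2\Big\},\qquad \frac{2-b}{N}<\sigma<\min\Big\{\frac{2-b}{N-2},\frac2N\Big\}.
\end{equation}
Thus \eqref{PVI} is intercritical, but freezing the coefficient $|x|^{-b}$ at any point $x\neq0$ gives a mass-subcritical NLS equation.

By Genoud and Stuart \cite[Appendix K]{GS} (see also \cite[Theorem 4.3.1]{Caz}), \eqref{PVI} has a maximal solution $u\in C([0,T^*):H^1)$, and uniqueness holds among weak solutions in $L^\infty_tH^1$. The flow conserves
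$$
M[u]=\int|u|^2\,dx\qquad\text{and}\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac1{2\sigma+2}\int|x|^{-b}|u|^{2\sigma+2}\,dx .
$$
Solutions with $T^*<\infty$ were found by Farah \cite{Farah} for data of finite variance, and by Bai and Li \cite{BL} for general data in the range \eqref{range}. For such a solution we write $\tau=T^*-t$, and we set
$$
\beta=\frac{2-N\sigma}{b}\in(0,1),\qquad d=2-N\sigma+b,\qquad a=\frac{\beta}{1+\beta}=\frac{2-N\sigma}{d}\in\Big(0,\frac12\Big).
$$
Cardoso and Farah \cite[Theorems 1.1 and 1.2]{CF} proved that, under \eqref{range}, every $H^1$ solution with $T^*<\infty$ satisfies
\begin{equation}\label{CFbound}
\int_t^{T^*}(T^*-t')\|\nabla u(t')\|_{L^2}^2\,dt'\le C(u_0)\,\tau^{2a}
\end{equation}
for $t$ near $T^*$. They also proved that the critical norm $L^{\sigma_c}$, $\sigma_c=\frac{2N\sigma}{2-b}$, concentrates in the ball $|x|\le c(u_0)\|\nabla u(t)\|_{L^2}^{-\beta}$.

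These results leave two questions open. Does any solution blow up as fast as \eqref{CFbound} allows? If so, what must it look like? Radial solutions cannot do so. They obey a stronger bound \cite{CFrad}, and Li \cite{Li} constructed collapsing rings that attain it. For the classical NLS equation, the radial bound is due to Merle, Rapha\"el and Szeftel \cite{MRS}, and rings were constructed in \cite{MRS} and by Holmer, Perelman and Roudenko \cite{HPR}. Those works produce particular solutions. As far as we know, an arbitrary solution blowing up at the extreme rate has not been described for any of these equations.

Our first result gives such a description. Let $Q$ be the positive radial $H^1$ solution of the \emph{homogeneous} equation $\Delta Q-Q+Q^{2\sigma+1}=0$ in $\R^N$, and let $M_Q=\|Q\|_{L^2}^2$. For $m>0$ define
\begin{equation}\label{rm}
\xi_*=\Big(\frac{2-N\sigma}{2\sigma+2-N\sigma}\Big)^{1/2},\qquad r(m)=\Big(\frac{2\xi_*}{a}\Big)^{a}\Big(\frac m{M_Q}\Big)^{\sigma/d},\qquad \lambda(m)=\frac{2\xi_*}{a\,r(m)},
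\end{equation}
and put $r(0)=0$. From \eqref{CFbound} and the Cauchy--Schwarz inequality on dyadic time intervals,
\begin{equation}\label{L1}
\int_t^{T^*}\|\nabla u(t')\|_{L^2}\,dt'\le C\tau^a .
\end{equation}
By local conservation of mass, $|u(t)|^2dx$ therefore converges weakly to a measure $\mu^*$ as $t\to T^*$. Here and below, weak convergence of measures is tested against $C_c$. We call $m^*=\mu^*(\{0\})$ the \emph{collapsing mass}.

\begin{thm}\label{T1}
Assume \eqref{range} and let $u$ be any $H^1$ solution of \eqref{PVI} with $T^*<\infty$.
\begin{enumerate}
\item[(i)] The following limit exists:
$$
\ell=\lim_{t\to T^*}\tau^{-2a}\int_t^{T^*}(T^*-t')\|\nabla u(t')\|_{L^2}^2\,dt' .
$$
Moreover, $\liminf_{t\to T^*}\tau^{2-2a}\|\nabla u(t)\|_{L^2}^2\ge a^2d\,\ell$.
\item[(ii)] Let $\mu_\tau=\tau^{Na}|u(\tau^ay,T^*-\tau)|^2\,dy$. Every sequence $\tau_n\to0$ has a subsequence along which $\mu_{c\tau_n}$ converges weakly, for all $c>0$, to a measure $\mu$ that does not depend on $c$. This measure is a finite or countable sum
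$$
\mu=m_0\delta_0+\sum_{j\ge1}m_j\delta_{y_j}
$$
with distinct points $y_j$, and
\begin{equation}\label{atoms}
0<|y_j|\le r(m_j),\qquad m_0+\sum_{j\ge1}m_j=m^*,\qquad \ell=\frac1{4d}\sum_{j\ge1}m_j|y_j|^2 .
\end{equation}
\end{enumerate}
\end{thm}

So there are only two possibilities. If $\ell=0$, the left side of \eqref{CFbound} is $o(\tau^{2a})$. If $\ell>0$, then $\|\nabla u(t)\|_{L^2}\gtrsim\tau^{a-1}$ at \emph{all} times near $T^*$, and the singularity is formed by point masses moving along the paths $x=\tau^ay_j$. Among the three lengths
$$\tau^{1-a}\ll\tau^{1/2}\ll\tau^a,$$
the first is the inverse of the gradient norm and the last is the distance to the origin. Neither is the parabolic one.

The next result gives the best constant in \eqref{CFbound} and identifies the extremal solutions. For $q\in\R^N\setminus\{0\}$ and $\theta\in\R$, the \emph{falling ground state} of mass $m$ is
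$$
\mathcal Q_m(\tau,q,\theta)(x)=\Big(\frac{m}{M_Q\lambda^N}\Big)^{1/2}Q\Big(\frac{x-q}\lambda\Big)\exp\Big(i\theta-i\xi_*\frac q{|q|}\cdot\frac{x-q}{\lambda}\Big),\qquad\lambda=\lambda(m)\tau^{1-a}.
$$

\begin{thm}\label{T2}
In the setting of Theorem \ref{T1},
\begin{equation}\label{sharp}
\ell\le\frac{m^*\,r(m^*)^2}{4d}.
\end{equation}
Suppose that $m^*>0$, and let
$$
\mathcal D(t)=\inf_{q,\theta}\Big\{\tau^{1-a}\big\|\nabla\big(u(t)-\mathcal Q_{m^*}(\tau,q,\theta)\big)\big\|_{L^2}+\big|\tau^{-a}|q|-r(m^*)\big|\Big\}.
$$
Then equality holds in \eqref{sharp} if and only if, for every $\eps>0$, the set $\{t\in(T^*-\tau,T^*):\mathcal D(t)>\eps\}$ has measure $o(\tau)$ as $\tau\to0$.
\end{thm}

We now show that this behavior occurs, for all parameters in \eqref{range}.

\begin{thm}\label{T3}
Assume \eqref{range}. Let $m_1,\dots,m_L>0$ and let $y_1,\dots,y_L\in\R^N$ be distinct points with $|y_j|=r(m_j)$. There exist an $H^1$ solution $u$ of \eqref{PVI} with $T^*<\infty$ and functions $q_j(t)$, $\theta_j(t)$ such that, as $t\to T^*$, we have $\tau^{-a}q_j(t)\to y_j$ and
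$$
\Big\|u(t)-\sum_{j}\mathcal Q_{m_j}(\tau,q_j,\theta_j)\Big\|_{L^2}+\tau^{1-a}\Big\|\nabla\Big(u(t)-\sum_{j}\mathcal Q_{m_j}(\tau,q_j,\theta_j)\Big)\Big\|_{L^2}\to0 .
$$
In particular $m^*=\sum_jm_j$ and
$$
\tau^{2-2a}\|\nabla u(t)\|_{L^2}^2\to\frac a{2d}\sum_jm_j\,r(m_j)^2 .
$$
Furthermore, $\|u(t)\|_{L^{\sigma_c}(|x|\le c\tau^a)}\to0$ for every $c<\min_jr(m_j)$.
\end{thm}

Taking $L=1$ shows that the exponent in \eqref{CFbound} and the constant in \eqref{sharp} are optimal. By splitting a given mass $m^*$ among several solitons, we obtain every positive value of $\ell$ permitted by \eqref{sharp}. Since $\tau^a\sim\|\nabla u(t)\|_{L^2}^{-\beta}$ for these solutions, the exponent in the concentration window of \cite{CF} is optimal too.

The proof of Theorem \ref{T1} also gives a result for the classical equation.

\begin{thm}\label{T4}
Let $u$ be a radial $H^1$ solution of $i\partial_tu+\Delta u+|u|^2u=0$ in $\R^3$ with $T^*<\infty$. Define $m^*$, $\mu_\tau$ and $\ell$ as above, with $a=1/3$. Then the limit $\ell$ exists. Every weak limit point of $\mu_\tau$ has the form $m_0\delta_0+\sum_{j\ge1}m_j\varsigma_{r_j}$, where $\varsigma_r$ is the uniform probability measure on the sphere $|y|=r$, and
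$$
0<r_j^3\le\frac{\sqrt3}{8\pi}\,m_j,\qquad m_0+\sum_{j\ge1}m_j=m^*,\qquad \ell=\frac1{12}\sum_{j\ge1}m_jr_j^2\le\frac1{12}\Big(\frac{\sqrt3}{8\pi}\Big)^{2/3}(m^*)^{5/3}.
$$
\end{thm}

Hence a radial solution can saturate the bound of \cite{MRS}, even along a sequence of times, only by concentrating mass on collapsing spheres. The solution of \cite{HPR} gives equality in the last inequality.

The heuristic picture is as follows. A soliton of fixed mass at distance $r$ from the origin has width of order $r^{1/\beta}$ and binding energy of order $-r^{-2/\beta}$. It should therefore move like a particle in an attractive potential, as in \cite{BJ}. Theorem \ref{T1} is then an analogue of the asymptotic self-similarity of total collisions in celestial mechanics, which goes back to Sundman (see \cite{McG}). We prove it through a monotonicity formula, Proposition \ref{Pmono}. The dissipation in that formula is a stress tensor that has no sign at a fixed time. The key Lemma \ref{Lvirial} shows that its local time averages are nonnegative, up to a power of $\tau$.

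The multiplier in Lemma \ref{Lvirial} is a smooth and localized variant of the one introduced by Yang \cite{Yang} and by Liu and Yang \cite{LY} to prove finite time blow-up for the NLS equation without symmetry. The ideas of building it from a marginal of the mass, and of using a monotone dependence on that marginal to control its time derivative, are theirs. The atoms of $\mu$ are obtained as in Lions \cite{Lions}. The proof of Theorem \ref{T3} follows the scheme of \cite{MRS,HPR}: a high order approximate solution, a mixed energy-momentum functional, and the backward compactness argument of Merle \cite{Merle}.

We do not prove that $\mu$ is independent of the subsequence, or that each atom is a solitary wave outside the extremal case. A pointwise in time version of \eqref{CFbound} and the stability of the solutions in Theorem \ref{T3} also remain open.

Section \ref{sec2} contains the virial estimate, the monotonicity formula and the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T4}. Section \ref{sec3} contains the proof of Theorem \ref{T3}. In both sections, $\chi_0$ is a smooth radial nonincreasing function that equals $1$ on $\{|y|\le1\}$ and $0$ on $\{|y|\ge2\}$. With $U_Q=\frac1{\sigma+1}\int Q^{2\sigma+2}$, the Pohozaev identities and \eqref{rm} give
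\begin{equation}\label{Poh}
\begin{gathered}
\|\nabla Q\|_{L^2}^2=\frac{N\sigma}2U_Q,\qquad \xi_*^2M_Q=\Big(1-\frac{N\sigma}2\Big)U_Q,\\
\lambda(m)=\Big(\frac{M_Q}{m}\Big)^{\frac{\sigma}{2-N\sigma}}r(m)^{1/\beta},\qquad \tau^{2-2a}\|\nabla\mathcal Q_m\|_{L^2}^2=\frac a{2d}\,m\,r(m)^2 .
\end{gathered}
\end{equation}

\section{General blow-up solutions in $H^1$}\label{sec2}

In this section $u$ is a solution with $T^*<\infty$, and constants may depend on $u$. Apart from the conservation laws, the local virial identity and \eqref{CFbound}, we use only that $0<2-N\sigma<b$. In particular the arguments apply when $N=1$, which is needed for Theorem \ref{T4}.

\subsection{Self-similar variables}

Let $s=-\log\tau$, $y=x/\tau^a$ and $h=\tau^{1-2a}$. Then $h$ decays exponentially in $s$, and we only consider large $s$. Define $v$ by
$$
u(x,t)=\tau^{-Na/2}e^{-ia|y|^2/(4h)}\,v(y,s).
$$
Since $2-2a-a(b+N\sigma)=(1-2a)N\sigma$, the equation becomes
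\begin{equation}\label{eqv}
ih\partial_sv+h^2\Delta v+\frac{a(1-a)}4|y|^2v+h^{N\sigma}|y|^{-b}|v|^{2\sigma}v=0 .
\end{equation}
We will often use that $a/\beta=1-a=b/d$. Introduce the densities
$$
\rho=|v|^2,\qquad J=h\im(\bar v\nabla v),\qquad K=h^2\re(\nabla v\otimes\nabla\bar v),\qquad U=\frac{h^{N\sigma}}{\sigma+1}|y|^{-b}|v|^{2\sigma+2},
$$
$$
S=K-\frac\sigma2\,U\,\mathrm{Id},\qquad k=\Big|h\nabla v-\frac{ia}2yv\Big|^2=\tr K-a\,y\cdot J+\frac{a^2}4|y|^2\rho .
$$
They satisfy
\begin{equation}\label{pw}
\Big|J-\frac a2y\rho\Big|\le\sqrt{\rho k},\qquad h\big|\nabla|v|\big|\le\sqrt k,\qquad |S|\le C\langle y\rangle^2(\rho+k+U).
\end{equation}
The local conservation of mass and the standard local virial identity read
\begin{equation}\label{C1}
\partial_s\rho+2\dv J=0,
\end{equation}
\begin{equation}\label{C2}
\frac d{ds}\int X\cdot J=\int\Big\{2\nabla X:S-(1-2a)X\cdot J+X\cdot y\Big(\frac{a(1-a)}2\rho-\frac{b}{|y|^2}U\Big)+\frac{h^2}2\nabla\dv X\cdot\nabla\rho\Big\}.
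\end{equation}
Here $X$ is any vector field in $C^2_c$ that coincides near the origin with a multiple of $y$, possibly zero. Integrals with no indicated variable are taken in $y\in\R^N$. We also have
\begin{equation}\label{C3}
\int k=\tau^{2-2a}\|\nabla u(t)\|_{L^2}^2,\qquad \int(k-U)=2\tau^{2-2a}E[u_0]=O(h^2),
\end{equation}
\begin{equation}\label{rate}
\tau^{-2a}\int_t^{T^*}(T^*-t')\|\nabla u(t')\|_{L^2}^2\,dt'=\int_s^\infty e^{-2a(s'-s)}\Big(\int k(s')\Big)ds' .
\end{equation}
Therefore \eqref{CFbound} gives
\begin{equation}\label{apriori}
\int_s^{s+1}\mathcal A(s')\,ds'\le C,\qquad\text{where}\quad\mathcal A=\int(\rho+k+U).
\end{equation}
No pointwise bound on $\mathcal A$ is available, so we average in time. A \emph{time weight} is a function $\psi\in C^1_c(0,1)$ with $\psi\ge0$ and $\int\psi=1$. We write $[f]_\psi(s)=\int\psi(s'-s)f(s')\,ds'$.

We need a local Gagliardo--Nirenberg inequality. If $\mathcal C$ is a cube of side $h^{1/2}$ and $0\le w\le1$, then
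\begin{equation}\label{GNloc}
\int_{\mathcal C}w|y|^bU\le C\Big(\int_{\mathcal C}\rho\Big)^{\sigma}\Big(\int_{\mathcal C}(k+h\rho)\Big)^{\frac{N\sigma}2}\Big(\int_{\mathcal C}w\rho\Big)^{1-\frac{N\sigma}2}.
\end{equation}
Indeed, the mass-critical Gagliardo--Nirenberg inequality on $\mathcal C$ and \eqref{pw} give
$$h^2\int_{\mathcal C}|v|^{2+4/N}\le C\Big(\int_{\mathcal C}\rho\Big)^{2/N}\int_{\mathcal C}(k+h\rho),$$
and \eqref{GNloc} follows from H\"older's inequality for the measure $w\,dy$.

\subsection{A virial type estimate}

\begin{lemma}\label{Lvirial}
There exist $\delta,C>0$ with the following property. Let $R\ge1$ and let $0\le\chi\le1$ be smooth and supported in $\{R^{-1}\le|y|\le R\}$, with $\|\chi\|_{C^2}\le R$. Then, for every unit vector $\nu$, every $\xi\in[-1,1]$, every time weight $\psi$ and all large $s_0$,
$$
\Big[\int\chi\,\big(S\nu\cdot\nu-2\xi J\cdot\nu+\xi^2\rho\big)\Big]_\psi(s_0)\ge-C_\psi R^C\,h(s_0)^\delta .
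$$
\end{lemma}

\begin{proof}
After a rotation, $\nu=e_1$. Let
$$S^\xi=S_{11}-2\xi J_1+\xi^2\rho=|h\partial_1v-i\xi v|^2-\frac\sigma2U .$$
We take $s\in[s_0,s_0+1]$ and set $\eps=h(s_0)^{1/4}$, so that $h\le\eps^4$. In this proof, $\lesssim$ allows a factor $C_\psi R^C$.

\emph{Step 1. The multiplier.} Write $y=(y_1,y')$ and $z=y_1-2\xi(s-s_0)$. A prime on a function of $z$ denotes $\partial_z$. Consider the marginals
$$
n(z,s)=\int\chi\rho\,dy',\qquad p(z,s)=\int\chi(J_1-\xi\rho)\,dy',\qquad F(z,s)=\int_{-\infty}^zn .
$$
The first two are supported in $|z|\le R+2$, and we work on $I=(-R-5,R+5)$. Since $v\in C_sH^1_{\rm loc}$, we have $n\in C_sW^{1,1}(I)$ and $p\in C_sL^2(I)$. By \eqref{C1} and \eqref{pw},
\begin{equation}\label{Fs}
\partial_sF=-2p+\Sigma,\qquad \Sigma=2\int_{-\infty}^z\!\int\nabla\chi\cdot J\,dy',\qquad\|\Sigma\|_{L^2(I)}^2\lesssim\mathcal A .
\end{equation}
In particular $F\in C^1_sL^2(I)$.

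Let $\vartheta(D)=\tanh(D/\eps^3)$. For each $s$, let $D\in H_0^1(I)$ be the solution of
\begin{equation}\label{eqD}
-D''+\eps^{-1}\vartheta(D)=n .
\end{equation}
It exists and is unique, as the minimizer of a strictly convex coercive functional. It is $C^2$ in $z$, and $D\ge0$ by the maximum principle. The implicit function theorem gives $D\in C^1_sH^1_0(I)$. We define
$$
g=\eps(F+D'),\qquad\text{so that}\qquad g'=\vartheta(D)\in[0,1].
$$
Since $D'\ge0$ at the left end of $I$ and $D'\le0$ at the right end, the nondecreasing function $g/\eps$ takes values in $[0,M[u_0]]$. So does $F$, and hence $|D'|\le M[u_0]$. It follows that
\begin{equation}\label{gb}
|g|\le C\eps,\qquad|g''|\le C\eps^{-3}.
\end{equation}
Integrating by parts, we find
$$
\int_I\partial_sg\,\partial_sF\,dz=\eps^{-1}\|\partial_sg\|_{L^2}^2+\int_I\frac{d\vartheta}{dD}(D)\,(\partial_sD)^2\,dz\ge\eps^{-1}\|\partial_sg\|_{L^2}^2 .
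$$
Together with \eqref{Fs}, this gives the one-sided bound
\begin{equation}\label{gs}
2\int_Ip\,\partial_sg\,dz\le\|\partial_sg\|_{L^2}\|\Sigma\|_{L^2}-\eps^{-1}\|\partial_sg\|_{L^2}^2\le\frac\eps4\|\Sigma\|_{L^2}^2\lesssim\eps\mathcal A .
\end{equation}

\emph{Step 2. The virial identity.} Let $\mathcal I=\int_Igp\,dz=\int\chi g(J_1-\xi\rho)$, so that $|\mathcal I|\lesssim\eps\mathcal A$. We use \eqref{C1} and \eqref{C2} with $X=\chi ge_1$. Apart from the last term of \eqref{C2}, the terms containing $g'$ are
$$
\int\chi g'\big\{-2\xi(J_1-\xi\rho)+2S_{11}-2\xi J_1\big\}=2\int\chi g'S^\xi ,
$$
where the first one comes from the motion of $z$. The terms containing $g$ itself are $\lesssim\eps\mathcal A$. By \eqref{gb} and $h|\nabla\rho|\le2\sqrt{\rho k}$, the last term of \eqref{C2} is $\lesssim h\eps^{-3}\mathcal A\le\eps\mathcal A$. Thus
$$
\Big|\frac{d\mathcal I}{ds}-\int_Ip\,\partial_sg\,dz-2\int\chi g'S^\xi\Big|\lesssim\eps\mathcal A .
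$$
We average against $\psi$, move the derivative onto $\psi$, and use \eqref{g%
s} and \eqref{apriori}. The result is
\begin{equation}\label{step2}
-\Big[\int\chi g'S^\xi\Big]_\psi(s_0)\lesssim\eps .
\end{equation}

\emph{Step 3. The remaining part.} Let $w=\chi(1-g')$, so that $wS^\xi\ge-\frac\sigma2wU$. The function $\Theta(D)=\int_0^D(1-\vartheta)$ takes values in $[0,\eps^3]$ and is concave. Hence $-(1-\vartheta(D))D''\le-(\Theta(D))''$. By \eqref{eqD}, every nonnegative $\varphi\in C_c^2(I)$ satisfies
$$
\int_I\varphi\,(1-g')\,n\,dz\le\eps^3\|\varphi''\|_{L^1}+\eps^{-1}\|\varphi\|_{L^1}.
$$
Choosing a bump function of width $\eps^2$, we get $\int_{\mathcal C}w\rho\le C\eps$ for every cube $\mathcal C$ of side $h^{1/2}$ parallel to the axes.

Let $\delta_1=\min\{\sigma,1-N\sigma/2\}$. In the last factor of \eqref{GNloc}, we use this bound for the power $\delta_1$ and $w\le1$ for the rest. Since $\int_{\mathcal C}\rho\le M[u_0]$, we obtain
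$$\int_{\mathcal C}wU\lesssim\eps^{\delta_1}\int_{\mathcal C}(k+\rho).$$
Summing over a grid of cubes gives $\int wU\lesssim\eps^{\delta_1}\mathcal A$. With \eqref{step2}, this proves the lemma for $\delta=\delta_1/4$.
\end{proof}

\subsection{A monotonicity formula}

Let $\omega_0$ be a smooth function that equals $1$ on $[0,1]$, is strictly decreasing on $[1,\infty)$, and equals $r^{-3}$ for $r\ge2$. For $R_0\ge2$, let $\omega(y)=\omega_0(|y|/R_0)$. Let $\Phi$ be the radial function with $\Phi(0)=0$ and $\nabla\Phi=2\omega y$. Then $\Phi=|y|^2$ for $|y|\le R_0$, and $\Phi$ has a finite limit $\Phi_\infty$ at infinity. With $\hat y=y/|y|$ and $c_0=\frac1\beta-1>0$, we define
$$
\mathcal F(s)=\int\Phi\rho-4\int\omega\,y\cdot J,\qquad B=c_0\,\omega^2\,\mathrm{Id}+|y||\nabla\omega|\,\hat y\otimes\hat y .
$$
The matrix $B$ is positive definite at every point. By \eqref{pw},
\begin{equation}\label{tight}
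|\omega\,y\cdot J|+|B:S|\le C\langle y\rangle^{-1}(\rho+k+U).
\end{equation}

\begin{prop}\label{Pmono}
If $R_0$ is large enough, there is $c>0$ such that
\begin{equation}\label{mono}
\frac18\frac{d\mathcal F}{ds}\ge\int B:S+c\int(1-\omega)\big(k+\omega|y|^2\rho\big)-Ch^{1/2}\mathcal A .
\end{equation}
Moreover, $\mathcal F(s)$ has a finite limit $\mathcal F_\infty$ as $s\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1. An identity.} By truncation, \eqref{C2} holds for $X=\omega y$. Together with \eqref{C1}, it gives
$$
\frac18\frac{d\mathcal F}{ds}=\int\omega\Big\{(1-a)\,y\cdot J-\tr S-\frac{a(1-a)}4|y|^2\rho+\frac b2U\Big\}+\int|y||\nabla\omega|\,S\hat y\cdot\hat y+O(h^2).
$$
On the other hand, $\tr K-U=\tr S-\frac{b\beta}2U$, and so
$$
\frac1\beta(k-U)=\frac1\beta\tr S-(1-a)\,y\cdot J+\frac{a(1-a)}4|y|^2\rho-\frac b2U .
$$
The expression in braces is therefore $c_0\tr S-\frac1\beta(k-U)$. Using \eqref{C3}, we arrive at
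\begin{equation}\label{ident}
\frac18\frac{d\mathcal F}{ds}=\int\Big\{c_0\,\omega\tr S+|y||\nabla\omega|\,S\hat y\cdot\hat y+\frac{1-\omega}\beta(k-U)\Big\}+O(h^2).
\end{equation}

\emph{Step 2. Proof of \eqref{mono}.} We have $\tr K+k\ge\frac{a^2}8|y|^2\rho$ and $N\sigma<2$. Hence the integrand in \eqref{ident} is at least
$$
B:S+(1-\omega)\Big(k+\frac{c_0a^2}8\,\omega|y|^2\rho-\frac2\beta U\Big).
$$
On a cube $\mathcal C\subset\{|y|\ge1\}$ of side $h^{1/2}$, \eqref{GNloc} with $w=1$ and Young's inequality give
$$
\frac2\beta\int_{\mathcal C}U\le\frac12\int_{\mathcal C}(k+h\rho)+C_1\int_{\mathcal C}|y|^{-2/\beta}\rho ,
$$
where $C_1$ does not depend on $R_0$. We multiply by the value of $1-\omega$ at the center of $\mathcal C$ and sum over a grid. As $\omega$ is Lipschitz,
$$
\frac2\beta\int(1-\omega)U\le\int(1-\omega)\Big(\frac k2+C_1|y|^{-2/\beta}\rho\Big)+Ch^{1/2}\mathcal A .
$$
Where $\omega\ne1$, we have $\omega|y|^2\ge R_0^3/(8|y|)\ge R_0^3|y|^{-2/\beta}/8$. So \eqref{mono} holds for large $R_0$, which we now fix.

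\emph{Step 3. The sign of the stress term.} We claim that, for some $\delta'>0$ and every time weight $\psi$,
\begin{equation}\label{BS}
\Big[\int B:S\Big]_\psi(s)\ge-C_\psi h(s)^{\delta'} .
\end{equation}
Let $R$ be large and $X_R=\chi_0(Ry)\,y$. The matrix $\nabla X_R$ is symmetric and bounded uniformly in $R$, and $\nabla X_R\le\mathrm{Id}$. In \eqref{C2} for $X_R$, the term with $b$ has a sign. Since $|X_R|\le2/R$ and $|\nabla^2X_R|\le CR$, we obtain
$$
\Big[\int\nabla X_R:S\Big]_\psi\ge-C_\psi(R^{-1}+hR).
$$
The matrix $B_R=\chi_0(y/R)B-c_0\nabla X_R$ is nonnegative and bounded. It is supported in $\{R^{-1}\le|y|\le2R\}$ and has Lipschitz constant $O(R)$. By the last inequality and \eqref{tight},
$$\Big[\int(B-B_R):S\Big]_\psi\ge-C_\psi(R^{-1}+hR).$$

Cover the support of $B_R$ by a smooth partition of unity $\{\chi_i\}$ at scale $R^{-4}$. It has $O(R^{5N})$ elements. Choose points $y_i\in\operatorname{supp}\chi_i$. Replacing $B_R$ by $\sum_i\chi_iB_R(y_i)$ changes $\int B_R:S$ by $O(R^{-1}\mathcal A)$, in view of \eqref{pw}. We diagonalize each $B_R(y_i)$ and apply Lemma \ref{Lvirial} to each eigenvector, with $\xi=0$ and with $R^9$ in place of $R$. Altogether,
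$$\Big[\int B:S\Big]_\psi\ge-C_\psi\big(R^{-1}+hR+R^{C}h^\delta\big).$$
Taking for $R$ a small negative power of $h$ proves \eqref{BS}.

\emph{Step 4. Convergence.} The function $[\mathcal F]_\psi$ is bounded, by \eqref{apriori} and \eqref{tight}. By \eqref{mono} and \eqref{BS}, its derivative is bounded below by an integrable function of $s$. Hence it has a limit. Averages with two different weights commute, so the limit $\mathcal F_\infty$ does not depend on $\psi$.

We next show that $d\mathcal F/ds\ge-C$. For any $\eta>0$ we have $\tr K\ge(1-\eta)k-C_\eta|y|^2\rho$. Also $\int U=\int k+O(1)$, and $\int_{|y|\ge1}U\le C(\int k)^{N\sigma/2}$ by the Gagliardo--Nirenberg inequality. Thus \eqref{ident} gives
$$
\frac18\frac{d\mathcal F}{ds}\ge c_0\Big(1-\eta-\frac{N\sigma}2\Big)\int k-C\Big(\int k\Big)^{N\sigma/2}-C_\eta ,
$$
which is bounded below if $\eta<1-N\sigma/2$. For $\psi$ supported in $(0,\eps)$, it follows that
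$$[\mathcal F]_\psi(s-\eps)-C\eps\le\mathcal F(s)\le[\mathcal F]_\psi(s)+C\eps .$$
We let $s\to\infty$ and then $\eps\to0$ to conclude that $\mathcal F(s)\to\mathcal F_\infty$.
\end{proof}

\subsection{Limit of the blow-up rate and resolution of the mass}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $s_n\to\infty$. By \eqref{apriori}, after passing to a subsequence, the translates by $s_n$ of $\rho,J,K,U,S,k$ converge weakly to Radon measures $\bar\rho,\bar J,\bar K,\bar U,\bar S,\bar k$ on $\R^N\times\R$. The identities \eqref{C1} and \eqref{C2} pass to the limit as distributions in $s$, and the term with $h^2$ disappears.

\emph{Step 1. The limit is stationary.} Lemma \ref{Lvirial} gives
\begin{equation}\label{poslim}
\bar S\nu\cdot\nu-2\xi\bar J\cdot\nu+\xi^2\bar\rho\ge0\quad\text{on }\{y\ne0\},\qquad|\nu|=1,\ |\xi|\le1 .
\end{equation}
In particular $\bar S\ge0$ there. Next use $X_R=\chi_0(Ry)y$ in the limit form of \eqref{C2}, and let $R\to\infty$. By dominated convergence,
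\begin{equation}\label{axis}
2\tr\bar S=b\,\bar U\quad\text{on }\{y=0\}.
\end{equation}
Since $B(0)=c_0\mathrm{Id}$, the measure $B:\bar S$ is nonnegative everywhere.

Now $\mathcal F$ converges, so $[d\mathcal F/ds]_\psi\to0$. We average \eqref{mono} and pass to the limit, using \eqref{tight} for large $y$. This gives $B:\bar S=0$ and
\begin{equation}\label{outer}
\operatorname{supp}\bar\rho\subset\{|y|\le R_0\},\qquad\lim_{n\to\infty}\int_{s_n-C}^{s_n+C}\int_{|y|\ge2R_0}k=0\quad\text{for every }C>0 .
\end{equation}
As $B$ is positive definite, $\bar S=0$ on $\{y\ne0\}$. On $\{y=0\}$, \eqref{axis} gives $\bar U=0$ and $\tr\bar K=0$.

Letting $\xi\to0^\pm$ in \eqref{poslim} shows that $\bar J=0$ on $\{y\neq0\}$. The inequality $|J|^2\le\rho\tr K$ shows that $\bar J=0$ on $\{y=0\}$ as well. Hence \eqref{C1} gives $\bar\rho=\mu\otimes ds$ for a measure $\mu$ on $\R^N$. By \eqref{C1}, \eqref{pw} and \eqref{apriori}, the function $s\mapsto\int\varphi\rho$ is uniformly H\"older continuous for each $\varphi\in C_c^1$. Therefore
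\begin{equation}\label{convrho}
\rho(s_n+s)\rightharpoonup\mu\quad\text{locally uniformly in }s\in\R .
\end{equation}
This is the convergence stated in (ii). Finally, \eqref{C2} with $\bar J=0$ and $\bar S=0$ reduces to a balance of forces, which yields
\begin{equation}\label{balance}
\bar U=\frac a{2d}|y|^2\mu\otimes ds,\qquad\tr\bar K=\frac{N\sigma}2\,\bar U,\qquad\bar k=\tr\bar K+\frac{a^2}4|y|^2\bar\rho=\bar U .
\end{equation}

\emph{Step 2. The limit is atomic.} Weinstein's sharp inequality \cite{W83} states that
$$
\frac1{\sigma+1}\int|f|^{2\sigma+2}\le U_Q\Big(\frac{\|\nabla f\|_{L^2}^2}{\|\nabla Q\|_{L^2}^2}\Big)^{\frac{N\sigma}2}\Big(\frac{\|f\|_{L^2}^2}{M_Q}\Big)^{\sigma+1-\frac{N\sigma}2},\qquad f\in H^1 .
$$
Let $y_*\ne0$ belong to the support of $\mu$, and let $\mathcal B$ be a small open ball centered at $y_*$. Apply the inequality to $f=\chi v$ with $\chi\in C_c^\infty(\mathcal B)$, $0\le\chi\le1$, and multiply it by $h^{N\sigma}$. Average over $s\in[s_n,s_n+1]$, using Jensen's inequality. Let $n\to\infty$ and then $\chi\uparrow\mathbf 1_{\mathcal B}$. By \eqref{Poh}, \eqref{convrho} and \eqref{balance},
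$$
\frac a{2d}\int_{\mathcal B}|y|^{b+2}d\mu\le U_Q\Big(\frac a{2dU_Q}\int_{\mathcal B}|y|^2d\mu\Big)^{\frac{N\sigma}2}\Big(\frac{\mu(\mathcal B)}{M_Q}\Big)^{\sigma+1-\frac{N\sigma}2}.
$$
We divide by $\mu(\mathcal B)>0$ and shrink $\mathcal B$ to $y_*$. Since $\frac{aM_Q}{2dU_Q}=\frac{a^2}{4\xi_*^2}$, we get
$$
|y_*|^{d}\Big(\frac a{2\xi_*}\Big)^{2-N\sigma}\le\Big(\frac{\mu(\{y_*\})}{M_Q}\Big)^\sigma,\qquad\text{that is,}\qquad|y_*|\le r\big(\mu(\{y_*\})\big).
$$
So every nonzero point of the support of $\mu$ is an atom, and the first condition in \eqref{atoms} holds.

\emph{Step 3. The total mass.} By local conservation of mass and \eqref{L1},
$$
\Big|\int\chi_0(y/R)\rho(s)-\int\chi_0\Big(\frac{x}{R\tau^a}\Big)d\mu^*\Big|\le\frac CR .
$$
Letting $s=s_n\to\infty$ and then $R\to\infty$ gives $\mu(\R^N)=m^*$.

\emph{Step 4. The rate.} Let $V=\int|y|^2d\mu$. The function $\Phi-\Phi_\infty$ vanishes at infinity, and $\Phi=|y|^2$ on the support of $\mu$. Hence, locally uniformly in $s$,
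$$
\int\Phi\rho(s_n+s)\to V+\Phi_\infty(M[u_0]-m^*).
$$
Since $\bar J=0$, the time averages of $\int\omega y\cdot J$ near $s_n$ tend to zero. The right side above is therefore equal to $\mathcal F_\infty$. Consequently \emph{$V$ does not depend on the sequence $(s_n)$}.

By \eqref{outer} and \eqref{balance}, the function $s\mapsto\int k(s_n+s)$ converges weakly to the constant $\frac a{2d}V$. With \eqref{rate} and \eqref{apriori}, we conclude that $\ell$ exists and equals $V/(4d)$. This completes the proof of (ii).

The same argument shows that, as $s\to\infty$, we have $\int\Phi\rho\to\mathcal F_\infty$ and that both $\int\omega|y|^2\rho$ and $\int\omega^2|y|^2\rho$ tend to $V$. Since $\mathcal F(s)\to\mathcal F_\infty$, it follows that $\int\omega y\cdot J\to0$. By \eqref{pw},
$$
\Big|\int\omega y\cdot\Big(J-\frac a2y\rho\Big)\Big|^2\le\int\omega^2|y|^2\rho\int k .
$$
Therefore $\liminf_{s\to\infty}\int k\ge a^2V/4=a^2d\,\ell$, which completes the proof of (i).
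\end{proof}

\subsection{The optimal constant}

\begin{proof}[Proof of Theorem \ref{T2}]
Inequality \eqref{sharp} follows from \eqref{atoms}, because $r$ is increasing. Suppose that $m=m^*>0$. The condition on $\mathcal D$ is equivalent to the convergence of $\mathcal D$ to zero in measure on $[s,s+1]$ as $s\to\infty$. If it holds, then \eqref{Poh}, \eqref{rate} and Fatou's lemma give equality in \eqref{sharp}.

Conversely, assume equality and take $s_n$ as in the previous proof. By \eqref{atoms}, $\mu=m\delta_{y_*}$ with $|y_*|=r(m)$. Let $\chi$ be a cut-off function that equals $1$ near $y_*$ and vanishes near the origin. For $s\in[0,1]$, set $h=h(s_n+s)$ and
$$
f_n(z,s)=h^{N/2}(\chi v)(y_*+hz,s_n+s),\qquad\mathcal G(f)=\|\nabla f\|_{L^2}^2-\frac{r(m)^{-b}}{\sigma+1}\int|f|^{2\sigma+2}dz .
$$
We recall the following consequence of \cite{CL} and of the uniqueness of $Q$ \cite{Kwong}, written with the help of \eqref{Poh}. The minimum of $\mathcal G$ under the constraint $\|f\|_{L^2}^2=m$ is $-\xi_*^2m/\lambda(m)^2=-a^2m\,r(m)^2/4$. Up to translations and phases, every minimizing sequence converges in $H^1$ to
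$$\Big(\frac m{M_Q\lambda(m)^N}\Big)^{1/2}Q\Big(\frac z{\lambda(m)}\Big).$$

By \eqref{convrho}, $\|f_n(s)\|_{L^2}^2\to m$ uniformly in $s$. By \eqref{balance},
$$
\int_0^1\mathcal G(f_n(s))\,ds\to\Big(\frac{N\sigma}2-1\Big)\frac a{2d}\,m\,r(m)^2=-\frac{a^2}4\,m\,r(m)^2 .
$$
Since the minimum of $\mathcal G$ depends continuously on the mass, $\mathcal G(f_n(s))$ tends to the minimum in $L^1(0,1)$. By \eqref{outer} and \eqref{balance}, we also have $\int_{\{\chi\ne1\}}k(s_n+s)\to0$ in $L^1(0,1)$. Along a further subsequence, both limits hold for almost every $s$.

For such $s$, the function $f_n(s)$ is asymptotic in $H^1$ to a ground state centered at a point $z_n$, and $hz_n\to0$ by \eqref{convrho}. Let $y_n=y_*+hz_n$. On bounded sets of $z-z_n$, the factor $e^{-ia|y|^2/(4h)}$ is asymptotic, up to a constant phase, to $e^{-iay_*\cdot(z-z_n)/2}$. Moreover $a\,r(m)/2=\xi_*/\lambda(m)$. Returning to $u$ and choosing $q=\tau^ay_n$, we see that $\mathcal D\to0$ at the times $s_n+s$. The sequence $(s_n)$ was arbitrary, so $\mathcal D\to0$ in measure.
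\end{proof}

\subsection{The radial cubic NLS equation}

\begin{proof}[Proof of Theorem \ref{T4}]
The odd function $w(x,t)=x\,u(|x|,t)$, $x\in\R$, solves
$$i\partial_tw+\partial_x^2w+x^{-2}|w|^2w=0 .$$
This is \eqref{PVI} with $N=1$, $\sigma=1$ and $b=2$, for which $a=1/3$, $d=3$, $\xi_*=1/\sqrt3$ and $M_Q=4$. The mass, the kinetic energy and the potential energy of $u$ are $2\pi$ times those of $w$. The bound \eqref{CFbound} with $a=1/3$ holds by \cite[Theorem 1.1]{MRS}.

The local virial identity for $w$ is standard for fields supported away from $0$. For an odd field $X$ that is linear near $0$, it follows from the three-dimensional identity for $X(|x|)x/|x|$. For this one integrates by parts, using
$$r^2|\partial_ru|^2=|\partial_rw|^2-\partial_r(|w|^2/r)\qquad\text{and}\qquad\Delta\dv\big(X(r)x/r\big)=X'''+4X''/r .$$

The proof of Theorem \ref{T1} therefore applies to $w$. Its limit measures are even. A pair of atoms at $\pm r_j$, each of mass $m_j/(4\pi)$, corresponds to a sphere of mass $m_j$. Since here $r(m)^3=\sqrt3\,m/2$, the theorem follows from \eqref{atoms}.
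\end{proof}

\section{Blow-up solutions with the maximal rate}\label{sec3}

We now prove Theorem \ref{T3}. We place the blow-up time at $0$, so that $\tau=-t$, and translate in time at the end. Let $f(u)=|u|^{2\sigma}u$, $\alpha=\min\{1,2\sigma\}$ and $(\phi_1,\phi_2)=\re\int\phi_1\bar\phi_2$.

\subsection{Approximate solutions}

Let $\Lambda=\frac1\sigma+z\cdot\nabla$, and define the linearized operator by
$$
\mathcal L\phi=L_+\re\phi+iL_-\im\phi,\qquad L_+=-\Delta+1-(2\sigma+1)Q^{2\sigma},\qquad L_-=-\Delta+1-Q^{2\sigma}.
$$
We use the following standard facts \cite{W85,Kwong,CGNT}.
\begin{itemize}
\item The kernel of $L_+$ is spanned by the $\partial_jQ$, and the kernel of $L_-$ is spanned by $Q$. Moreover $L_+\Lambda Q=-2Q$ and $L_-(zQ)=-2\nabla Q$.
\item Let $Y=(i\Lambda Q,\,zQ,\,i\nabla Q,\,Q)$, viewed as a list of $2N+2$ functions. Since $\sigma<2/N$, there is $c>0$ such that
\begin{equation}\label{coer}
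(\mathcal L\phi,\phi)\ge c\|\phi\|_{H^1}^2-c^{-1}\sum_l(\phi,Y_l)^2,\qquad\phi\in H^1 .
\end{equation}
\item Let $\mathcal Y$ be the space of smooth functions each of whose derivatives is $O(\langle z\rangle^Ce^{-|z|})$ for some $C$. Then $Q\in\mathcal Y$ and $Q\ge c\langle z\rangle^{-N}e^{-|z|}$.
\end{itemize}
If $H\in\mathcal Y$ is orthogonal to $\ker\mathcal L$, the solutions of $\mathcal L\phi=H$ belong to $\mathcal Y$. This follows from elliptic regularity and the exponential decay of the kernel of $(1-\Delta)^{-1}$. Note also that
\begin{equation}\label{nondeg}
(\Lambda Q,Q)=\frac{2-N\sigma}{2\sigma}M_Q\ne0,\qquad(z_jQ,\partial_lQ)=-\frac{M_Q}2\delta_{jl}.
\end{equation}
Together with parity, this shows that the matrix $(iY_j,Y_l)$ is invertible.

Given parameters $\lambda>0$, $q\in\R^N\setminus\{0\}$, $\xi\in\R^N$ and $\theta\in\R$, let
$$
\mathcal T\phi(x)=\Big(\frac{|q|^{b/2}}\lambda\Big)^{1/\sigma}e^{i\theta+i\xi\cdot z}\phi(z),\qquad z=\frac{x-q}\lambda,\qquad\eta=\frac{\lambda q}{|q|^2},\qquad\eps=|\eta|=\frac\lambda{|q|}.
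$$
The parameters depend on time, and in this section a prime denotes $\lambda^2\partial_t$. Define $\gamma=(\gamma_1,\gamma_2,\gamma_3,\gamma_4)\in\R^{2N+2}$ by
$$
\gamma_1=-\frac{\lambda'}\lambda,\qquad\gamma_2=-\xi'+\frac{\lambda'}\lambda\xi,\qquad\gamma_3=2\xi-\frac{q'}\lambda,\qquad\gamma_4=1-|\xi|^2-\theta'+\xi\cdot\frac{q'}\lambda .
$$
Then
\begin{equation}\label{etaxi}
\xi'=-\gamma_2-\gamma_1\xi,\qquad\eta'=-\gamma_1\eta+(|\eta|^2\mathrm{Id}-2\eta\otimes\eta)(2\xi-\gamma_3).
\end{equation}
A direct computation gives $(i\partial_t+\Delta)\mathcal T\phi+|x|^{-b}f(\mathcal T\phi)=\lambda^{-2}\mathcal T\mathcal E(\phi)$, where
\begin{align*}
\mathcal E(\phi)&=i\phi'+\Delta\phi-\phi+\mathcal M\phi+\big(1+2\eta\cdot z+|\eta|^2|z|^2\big)^{-b/2}f(\phi),\\
\mathcal M&=i\gamma_1\Lambda+\gamma_2\cdot z+i\gamma_3\cdot\nabla+\gamma_4+\frac{ib}{2\sigma}\,\eta\cdot(2\xi-\gamma_3).
\end{align*}

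\begin{lemma}\label{Lprofile}
For every $n\ge1$ there exist a profile
$$P=\chi_0(\sqrt\eps z)(Q+P_1+\dots+P_n)$$
and a map $\Gamma=(\Gamma_1,\Gamma_2,0,0)$ with the following properties. Each $P_l$ is a polynomial in $(\eta,\xi)$ with coefficients in $\mathcal Y$, homogeneous of degree $l$ in $\eta$. The map $\Gamma$ is a polynomial in $(\eta,\xi)$, is $O(N)$-equivariant, and satisfies
\begin{equation}\label{Gamma}
\Gamma_1=-\frac2\beta\,\eta\cdot\xi+O(\eps^2),\qquad\Gamma_2=\frac2\beta\,\xi_*^2\,\eta+O(\eps^2).
\end{equation}
Along any $C^1$ path of parameters with $|\xi|\le2$ and $\eps\le\eps_0(n)$,
\begin{equation}\label{err}
\|\mathcal E(P)-(\gamma-\Gamma)\cdot Y\|_{H^1}\le C\eps|\gamma-\Gamma|+C_n\eps^{n+1}.
\end{equation}
If in addition $|\gamma-\Gamma|\le\eps$, then
\begin{equation}\label{pwP}
|P-Q|+|iP'+\mathcal MP|\le C\eps\langle z\rangle^CQ\quad\text{for }|z|\le\log^2\eps ,
\end{equation}
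while $P$ and $iP'+\mathcal MP$ are $O(\eps^\infty e^{-|z|/2})$ for $|z|\ge\log^2\eps$. The constant $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
First take $\gamma=\Gamma$, omit the cut-off, and expand $\mathcal E(P)$ formally in powers of $\eta$. For the nonlinear term we write $f(P)=Q^{2\sigma+1}f(1+\sum_lP_l/Q)$. The function $f$ is smooth near $1$, and all derivatives of $P_l/Q$ have polynomial growth. Hence all coefficients of the expansion belong to $\mathcal Y$.

By \eqref{etaxi}, the operation $P\mapsto P'$ raises the degree in $\eta$. Let $\Gamma_{1,l}$ and $\Gamma_{2,l}$ be the parts of $\Gamma_1$ and $\Gamma_2$ of degree $l$. The terms of degree $l$ in $\mathcal E(P)$ vanish if and only if
$$
-\mathcal LP_l+i\Gamma_{1,l}\Lambda Q+\Gamma_{2,l}\cdot zQ=H_l ,
$$
where $H_l$ is determined by the previous steps. By \eqref{nondeg}, there is a unique solution $(P_l,\Gamma_{1,l},\Gamma_{2,l})$ with $P_l\perp\ker\mathcal L$. Uniqueness gives the equivariance. For $l=1$,
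$$H_1=b\,(\eta\cdot z)\,Q^{2\sigma+1}-\frac{ib}\sigma(\eta\cdot\xi)\,Q .$$
Pairing with $iQ$ and $\nabla Q$ and using \eqref{Poh}, we obtain \eqref{Gamma}.

In the region $|z|\le\log^2\eps$, the cut-off equals $1$ and $\sum_lP_l/Q$ tends to zero uniformly as $\eps\to0$. Taylor's formula then bounds the remainder in $H^1$ by $C_n\eps^{n+1}$. In the complementary region, each term and its gradient is $O(\eps^\infty e^{-|z|/2})$. Here we only use that $f$ is $C^1$ and that $\eps|z|\le2\sqrt\eps$ on the support of $P$.

For general $\gamma$, the expression $\mathcal E(P)$ is affine in $\gamma$. By \eqref{etaxi}, its linear part differs from $Y$ by $O(\eps)$. This proves \eqref{err}, and \eqref{pwP} follows in the same way. For $\eps\le\eps_0(n)$, the terms of degree at least two are absorbed in constants that depend only on the terms of degree zero and one.
\end{proof}

\begin{lemma}\label{Lode}
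Let $m>0$ and $|\nu|=1$. The system $\gamma=\Gamma$ has a solution $(\bar\lambda,\bar q,\bar\xi,\bar\theta)$, defined for small $\tau>0$, such that
$$
\tau^{a-1}\bar\lambda\to\lambda(m),\qquad\tau^{-a}\bar q\to r(m)\nu,\qquad\bar\xi\to-\xi_*\nu\qquad\text{as }\tau\to0 .
$$
\end{lemma}

\begin{proof}
By equivariance, we can look for a solution with $q=r\nu$ and $\xi=-\zeta\nu$, $\zeta>0$. Then $r'=-2\lambda\zeta$. In the variable $\varrho=-\log r$, \eqref{etaxi} and \eqref{Gamma} give a smooth autonomous system
$$
\frac{d\eps}{d\varrho}=-\Big(\frac1\beta-1\Big)\eps+O(\eps^2),\qquad\frac{d\zeta}{d\varrho}=-\frac{\zeta^2-\xi_*^2}{\beta\zeta}+O(\eps).
$$
The point $(\eps,\zeta)=(0,\xi_*)$ is a hyperbolic sink. A nearby trajectory with $\eps>0$ satisfies $\zeta\to\xi_*$ and $\lambda r^{-1/\beta}\to c$ for some $c>0$. As $\beta\ne1$, a translation in $\varrho$ allows us to take $c=(M_Q/m)^{\sigma/(2-N\sigma)}$.

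Since $dr/dt=-2\zeta/\lambda$ and $1+1/\beta=1/a$, the radius $r$ vanishes in finite time. We choose that time to be $0$, and obtain $r^{1/a}/\tau\to2\xi_*/(ac)$. The lemma now follows from \eqref{rm} and \eqref{Poh}.
\end{proof}

\subsection{Uniform estimates and existence of blow-up solutions}

Let $p$ be a large number, to be fixed below, and choose $n$ with $(1-2a)n>p+1$. Lemma \ref{Lode}, applied to $m_j$ and $\nu=y_j/|y_j|$, gives parameters $(\bar\lambda_j,\bar q_j,\bar\xi_j,\bar\theta_j)$ for $1\le j\le L$. To any parameters close to these we associate the operators $\mathcal T_j$, the profiles $P^{(j)}$ and the sum
$$W=\sum_j\mathcal T_jP^{(j)} .$$
We have $\lambda_j\sim\tau^{1-a}$, $|q_j|\sim\tau^a$ and $\eps_j\sim\tau^{1-2a}$, so that $\eps_j\lambda_j^{-2}\sim\tau^{-1}$. The $j$th term of $W$ is supported in a ball of radius $o(\tau^a)$ around $q_j$. For small $\tau$ these balls are disjoint and avoid the origin.

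\begin{prop}\label{Pback}
If $p$ is large enough, there is $\tau_0>0$ with the following property. Let $t_1\in(-\tau_0,0)$, and let $u$ be the solution whose value at $t_1$ is the sum $W$ with parameters $(\bar\lambda_j,\bar q_j,\bar\xi_j,\bar\theta_j)(t_1)$. Then $u$ is defined on $[-\tau_0,t_1]$. On this interval $u=W+w$, with $C^1$ parameters, and
\begin{equation}\label{boot}
\mathcal N:=\|w\|_{L^2}+\tau^{1-a}\|\nabla w\|_{L^2}\le\tau^p,\qquad\mathfrak d:=\sum_j\Big(\frac{|\lambda_j-\bar\lambda_j|}{\tau^{1-a}}+\frac{|q_j-\bar q_j|}{\tau^a}+|\xi_j-\bar\xi_j|\Big)\le\tau^{p/2}.
\end{equation}
\end{prop}

\begin{proof}
The constants $C$ and $c$ below do not depend on $p$, $n$ or $t_1$, provided that $p$ is large and $\tau_0$ is small in terms of $p$ and $n$.

Let $w_j=\mathcal T_j^{-1}w$, so that $\|w_j\|_{H^1}\le C\mathcal N$. By the implicit function theorem and the invertibility of $(iY_j,Y_l)$, we can choose $C^1$ parameters such that
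\begin{equation}\label{orth}
\big(w_j,\chi_0(\sqrt{\eps_j}z)Y_l\big)=0\quad\text{for all }j,l .
\end{equation}
This is possible as long as \eqref{boot} holds. At time $t_1$ we have $\mathcal N=\mathfrak d=0$. We assume \eqref{boot} on an interval $[t_2,t_1]\subset[-\tau_0,t_1]$ and improve both bounds by a factor $2$. The proposition then follows by continuity and the blow-up alternative in $H^1$.

\emph{Step 1. The parameters.} Fix $j$ and drop it from the parameters. On $\{|z|\le2\eps^{-1/2}\}$, the bounds on $P$ in Lemma \ref{Lprofile} give
$$
iw_j'-\mathcal Lw_j+\mathcal Mw_j+\mathcal E(P)=O\big(\eps|w_j|+|w_j|^{1+\alpha}+|w_j|^{1+2\sigma}\big).
$$
We differentiate \eqref{orth} in time. Each $\mathcal L(iY_l)$ is a linear combination of the components of $Y$. So \eqref{orth} shows that the contribution of $\mathcal Lw_j$ is $O(\eps^\infty\mathcal N)$. The terms coming from $\mathcal M$ and from the cut-off are $O((\eps+|\gamma-\Gamma|)\mathcal N)$. By \eqref{err} and the invertibility of $(iY_j,Y_l)$,
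\begin{equation}\label{mod}
|\gamma-\Gamma|\le C\big(\eps\mathcal N+\mathcal N^{1+\alpha}\big)+C_n\eps^{n+1}\le C\eps\tau^p,\qquad\text{and hence}\qquad\|\mathcal E(P)\|_{H^1}\le C\eps\tau^p .
\end{equation}
In the variables $(\tau^{a-1}\lambda,\tau^{-a}q,\xi)$ and the time $t$, the system $\gamma=\Gamma$ is given by a vector field with Lipschitz constant $C/\tau$. By \eqref{mod}, our parameters solve it up to an error $C\tau^{p-1}$. Thus
$$
\mathfrak d(t)\le C\int_0^\tau\big(\tilde\tau^{p/2-1}+\tilde\tau^{p-1}\big)\,d\tilde\tau\le\frac Cp\,\tau^{p/2}.
$$

\emph{Step 2. A coercive functional.} Fix a small $c_1>0$ such that the functions $\varphi_j=\chi_0((\tau^{-a}x-y_j)/c_1)$ have disjoint supports that avoid the origin. Then $\varphi_j=1$ on the support of $\mathcal T_jP^{(j)}$. Set
$$
\Xi=\sum_j\varphi_j\frac{\xi_j}{\lambda_j},\qquad\Omega=\tau^{2a-2}\Big(1-\sum_j\varphi_j\Big)+\sum_j\frac{\varphi_j}{\lambda_j^2},\qquad A=\Omega+|\Xi|^2,
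$$
$$
G=\frac{|W+w|^{2\sigma+2}-|W|^{2\sigma+2}}{2\sigma+2}-\re\big(f(W)\bar w\big),\qquad N_1=f(W+w)-f(W),\qquad N_2=N_1-df(W)w .
$$
The gradients of $G$ with respect to $w$ and $W$ are $N_1$ and $N_2$, respectively. Define
$$
\mathcal H=\frac12\int|(\nabla-i\Xi)w|^2\,dx+\frac12\int\Omega|w|^2\,dx-\int|x|^{-b}G\,dx .
$$
By \eqref{range}, $\int|x|^{-b}|w|^{2\sigma+2}\le C\|w\|_{H^1}^{2\sigma+2}$. So $\mathcal H$ differs from its quadratic part in $w$ by $O(\tau^{-C}\mathcal N^{2+\alpha})$, which is negligible for large $p$.

Take a partition of unity $1=\sum_{j=0}^L\phi_j^2$ at scale $\tau^a$. For $j\ge1$, we require $\phi_j$ to be supported in $\{\varphi_j=1\}$ and to equal $1$ on a smaller concentric ball. The localization error is $O(\tau^{-2a}\mathcal N^2)=o(\tau^{2a-2}\mathcal N^2)$. The part with $j=0$ is coercive, since $W=0$ on the support of $\phi_0$. For $j\ge1$, the quadratic part is a positive multiple, of size $\tau^{2a-2}$, of
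$$(\mathcal L(\phi_jw_j),\phi_jw_j)+o(\mathcal N^2).$$
By \eqref{coer} and \eqref{orth}, we conclude that
\begin{equation}\label{Hcoer}
\mathcal H\ge c\,\tau^{2a-2}\mathcal N^2 .
\end{equation}

\emph{Step 3. The variation of $\mathcal H$.} We have $\partial_tw=i(\Delta w+|x|^{-b}N_1+\Psi)$, where
$$\Psi=\sum_j\lambda_j^{-2}\mathcal T_j\mathcal E(P^{(j)}).$$
The gauge invariance of $G$ and the chain rule give
$$\re(N_1\overline{iw})+\re(N_2\overline{iW})=0,\qquad\nabla G=\re(N_1\nabla\bar w)+\re(N_2\nabla\bar W).$$
Using these two relations, we compute
\begin{equation}\label{dH}
\begin{split}
\frac{d\mathcal H}{dt}={}&\big(-(\nabla-i\Xi)^2w+\Omega w-|x|^{-b}N_1,\ i\Psi\big)\\
&-\big(|x|^{-b}N_2,\ \partial_tW+2\Xi\cdot\nabla W-iAW\big)+\mathcal R,
\end{split}
\end{equation}
where
\begin{align*}
\mathcal R=\int\Big\{&\frac12\big(\partial_tA+\Delta\dv\Xi\big)|w|^2+(\nabla A-\partial_t\Xi)\cdot\im(\bar w\nabla w)-2\nabla\Xi:\re(\nabla w\otimes\nabla\bar w)\\
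&-2\dv(|x|^{-b}\Xi)\,G+|x|^{-b}(\dv\Xi)\re(N_1\bar w)\Big\}dx .
\end{align*}
To justify \eqref{dH} for $H^1$ solutions, expand $\mathcal H$ in terms of $u$ and of the smooth function $W$. Then use the conservation of energy and the local identities for the mass and momentum of $u$.

By \eqref{mod}, each time derivative of $A$ or $\Xi$ costs a factor $\tau^{-1}$. Each space derivative costs a factor $\tau^{-a}$. Also $|\Xi|\le C\tau^{a-1}$, $A\le C\tau^{2a-2}$, and $|x|\sim\tau^a$ on the support of $\Xi$. Hence $|\mathcal R|\le C\tau^{2a-3}\mathcal N^2$.

After rescaling around each soliton, the first term of \eqref{dH} is bounded by
$$C\sum_j\lambda_j^{-4}\,\mathcal N\,\|\mathcal E(P^{(j)})\|_{H^1}\le C\tau^{2a-3+2p}.$$

For the second term, note that on the $j$th support
$$
\partial_tW+2\Xi\cdot\nabla W-iAW=-i\lambda_j^{-2}\,\mathcal T_j\big(iP'+\mathcal MP\big).
$$
Let $\tilde N_2=f(P+w_j)-f(P)-df(P)w_j$. In the region $|z|\le\log^2\eps$ we have $|P|\sim Q$. By considering separately $|w_j|\le|P|/2$ and $|w_j|>|P|/2$, we get
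$$
|\tilde N_2|\le CQ^{2\sigma-1}|w_j|^2+C|w_j|^{2\sigma+2}.
$$
Then \eqref{pwP} gives $|\tilde N_2|\,|iP'+\mathcal MP|\le C\eps(|w_j|^2+|w_j|^{2\sigma+2})$ in this region. The region $|z|\ge\log^2\eps$ contributes $O(\tau^\infty)$. So the second term of \eqref{dH} is also bounded by $C\tau^{2a-3+2p}$.

We integrate \eqref{dH} from $t_1$, where $\mathcal H=0$. By \eqref{Hcoer},
$$
\mathcal N^2\le\frac C{2p+2a-2}\,\tau^{2p}.
$$
For $p$ large, this estimate and Step 1 improve \eqref{boot} by a factor $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Proposition \ref{Pback} to a sequence of times $t_1$ increasing to $0$. On each compact subinterval of $[-\tau_0,0)$, the resulting solutions are bounded in $L^\infty_tH^1\cap W^{1,\infty}_tH^{-1}$. By \eqref{mod}, their parameters are equicontinuous there. Along a subsequence, the parameters converge locally uniformly, with phases taken modulo $2\pi$. The solutions converge, for each $t$, weakly in $H^1$ and strongly in $L^r_{\rm loc}$ for $r<\frac{2N}{N-2}$.

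The limit $u$ is a weak solution in $L^\infty_{\rm loc}([-\tau_0,0):H^1)$. By uniqueness, it belongs to $C([-\tau_0,0):H^1)$. It satisfies $u=W+w$ and \eqref{boot}, by weak lower semicontinuity of the norms.

Lemma \ref{Lode} and \eqref{Poh} give
$$
\tau^{-a}q_j\to y_j,\qquad\tau^{a-1}\lambda_j\to\lambda(m_j),\qquad\xi_j\to-\xi_*\frac{y_j}{|y_j|},\qquad|q_j|^{b/\sigma}\lambda_j^{N-2/\sigma}\to\frac{m_j}{M_Q}.
$$
Moreover $P^{(j)}\to Q$ in $H^1$. This proves the stated decomposition. The limit of $\tau^{2-2a}\|\nabla u(t)\|_{L^2}^2$ then follows from \eqref{Poh}, and in particular $u$ blows up at time $0$.

Finally, let $c<\min_jr(m_j)$. For small $\tau$ we have $u=w$ on $\{|x|\le c\tau^a\}$, and $\|w\|_{L^{\sigma_c}}\le C\|w\|_{H^1}\le C\tau^{p-1}\to0$.
\end{proof}

\end{document}
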